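# Positivity and the Landau–Ginzburg Description of the N = 2 Minimal Models

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the two-dimensional $N=2$ Wess–Zumino field with superpotential $W(\phi)=\phi^{k+2}/(k+2)$, $k\ge1$, without ultraviolet or volume cutoff. We prove that its long-distance limit is the $k$-th $N=2$ minimal model, in the following sense. The field $\phi$ has scaling dimension $1/(k+2)$. All its rescaled correlation functions converge to those of the basic chiral primary field of the minimal model. The rescaled currents generate two $N=2$ superconformal algebras with central charge $3k/(k+2)$. The main tools are a correlation inequality for the Feynman–Kac measure, including its fermion determinant, and a monotonicity principle for correlation functions with dihedral symmetry.

## I. Introduction

Fix an integer $k\ge1$, and set $q=1/(k+2)$. The Landau–Ginzburg model with superpotential $W(\phi)=q\phi^{k+2}$ couples a complex scalar field to a Dirac field. With $\partial=2\partial_z$ and $\bar\partial=2\partial_{\bar z}$, its formal Euclidean weight is

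$$\exp\int\Big(-|\nabla\phi|^2-|W'|^2+\bar\psi_+\bar\partial\psi_++\psi_-\partial\bar\psi_-+W''\psi_+\psi_-+\overline{W''}\,\bar\psi_-\bar\psi_+\Big)d^2z .$$

Kastor, Martinec, and Shenker, and Vafa and Warner [2], conjectured that this theory is critical and that at long distances it becomes the $N=2$ minimal model with $c=3k/(k+2)$. The coupling can be scaled to one, so the problem has no small parameter.

Witten [3] supported the conjecture by computing a twisted partition function. His paper motivated Jaffe's study of twist positivity [1] and of the elliptic genus [4]. The Wess–Zumino model was constructed on a cylinder in [5], and in infinite volume in a massive regime, by a cluster expansion, in [6]. At criticality, the exponent and central charge have been measured numerically [7]. We know of no earlier proof of their values.

A point made in [1] is that a Feynman–Kac *measure* makes classical inequalities available, while fermions usually destroy positivity. In this model positivity survives the fermions, and we use it to prove the conjecture for the correlation functions.

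We first describe the limit. Take distinct points $x_1,\dots,x_{2N}\in\mathbb C$ and signs $\epsilon_a=\pm1$ with sum zero. Let $\mathbb V$ be the $SU(2)$-invariant subspace of $(\mathbb C^2)^{\otimes2N}$. Let $\Omega_{ab}$ be the transposition of two factors, minus $\frac12$. The Knizhnik–Zamolodchikov (KZ) equations [8] are

$$\partial_{x_a}\hat\Psi=q\sum_{b\ne a}\frac{\Omega_{ab}}{x_a-x_b}\hat\Psi .\tag{I.1}$$

Let $\mathcal E_N$ be the space of single-valued functions with values in $\mathbb V\otimes\mathbb V$ that are equivariant under sign-preserving permutations, and that satisfy (I.1) in the first factor and its conjugate in the second. This space is one-dimensional (§VIII). It is spanned by the correlation function of the level $k$ Wess–Zumino–Witten model. Set

$$\mathcal M_N=\prod_{a<b}|x_a-x_b|^{-q\epsilon_a\epsilon_b}\,\hat\Psi_{\epsilon,\epsilon},$$

normalized so that $\mathcal M_0=1$, and $|x_a-x_b|^{2q}\mathcal M_N\to\mathcal M_{N-1}$ when two points of opposite sign merge. By the coset construction [9], these are the correlation functions of the basic chiral primary field of the minimal model.

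We define the interacting theory on spheres of radius $R$, and write $\phi^+=\phi$, $\phi^-=\bar\phi$.

**Theorem I.1.** *There is a set of radii of density one, in which every sequence $R\to\infty$ has a subsequence along which the Schwinger functions converge. Each limit has the following properties.*

a. *There is a constant $\alpha_k>0$, depending only on $k$, such that*
$$\lim_{t\to\infty}t^{2Nq}\Big\langle\prod_{a=1}^{2N}\phi^{\epsilon_a}(tx_a)\Big\rangle=\alpha_k^N\,\mathcal M_N(x),$$
*locally uniformly at distinct points. In particular, $\langle\phi(x)\bar\phi(0)\rangle\sim\alpha_k|x|^{-2/(k+2)}$.*

b. *The rescaled fermion currents and their supersymmetry descendants converge along subsequences, jointly with $\phi$. In every such limit they generate two commuting $N=2$ superconformal algebras with $c=3k/(k+2)$, for which $\phi$ is a chiral primary of weights $(q/2,q/2)$.*

For the cubic superpotential, $\mathcal M_N=\prod_{a<b}|x_a-x_b|^{2\epsilon_a\epsilon_b/3}$. Thus the limit is an imaginary exponential of the massless free field. We do not prove uniqueness of the state before scaling. Nor do we treat the Ramond sector or the $D$ and $E$ series.

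In §II–IV we build the theory, together with its deformation $W-b\phi$. We show that the correlations of $\phi$ increase with $b\ge0$. Using spheres to obtain Euclidean invariance follows [10].

In §V we show that an operator of spin $s$ decays at least like $r^{-|s|}$ in correlations of *every* order, and that each supercharge gains a further factor $r^{-1/2}$. For two-point functions, this is the positivity behind Zamolodchikov's theorem [11].

In §VI we apply these rules to Witten's current at $b>0$. Comparison with $b=0$ gives the sharp upper bound on $\phi$, and the field equation gives a sum rule that prevents the limit from vanishing. In §VII–VIII we derive the superconformal algebra, a null vector, and the KZ equations.

## II. The Model on the Sphere

### II.1 Fields and Supercharges

Let $\mathbb S$ be the sphere of radius $R\ge\frac12$, with metric $g^2|dz|^2$, where $g=(1+|z|^2/4R^2)^{-1}$. Its chordal distance is $d(z,w)=|z-w|\sqrt{g(z)g(w)}$. These spheres have uniformly bounded geometry, so the usual Sobolev inequalities hold uniformly in $R$.

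Write $\phi$ as a constant $c$ plus a field of mean zero. Let $dm$ be Lebesgue measure in $c$ times the massless Gaussian measure. With $C=-\frac1{2\pi}\log|z|$, the free contractions are

$$\langle\phi\bar\phi\rangle=C,\qquad\langle\psi_+\bar\psi_+\rangle=\partial C,\qquad\langle\psi_-\bar\psi_-\rangle=\bar\partial C,\qquad\langle F\bar F\rangle=\Delta C=-\delta .$$

Under rotations, $\psi_+,\bar\psi_+$ transform with weights $(\frac12,0)$, and $\psi_-,\bar\psi_-$ with weights $(0,\frac12)$. The auxiliary fields $F,\bar F$ have weights $(\frac12,\frac12)$. Four odd derivations preserve the contractions. Their nonzero values are

$$\begin{aligned}
Q_+&:\ \phi\mapsto\psi_+,&&\psi_-\mapsto F,&&\bar\psi_+\mapsto\partial\bar\phi,&&\bar F\mapsto-\partial\bar\psi_-,\\
Q_-&:\ \phi\mapsto\psi_-,&&\psi_+\mapsto-F,&&\bar\psi_-\mapsto\bar\partial\bar\phi,&&\bar F\mapsto\bar\partial\bar\psi_+,\\
\bar Q_+&:\ \bar\phi\mapsto\bar\psi_+,&&\bar\psi_-\mapsto-\bar F,&&\psi_+\mapsto\partial\phi,&&F\mapsto\partial\psi_-,\\
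\bar Q_-&:\ \bar\phi\mapsto\bar\psi_-,&&\bar\psi_+\mapsto\bar F,&&\psi_-\mapsto\bar\partial\phi,&&F\mapsto-\bar\partial\psi_+.
\end{aligned}$$

The nonzero anticommutators are $\{Q_+,\bar Q_+\}=\partial$ and $\{Q_-,\bar Q_-\}=\bar\partial$. The *axial charge* is $-1$ for $\psi_+,\bar\psi_-$, it is $+1$ for $\bar\psi_+,\psi_-$, and it is zero for the bosons.

The reflection $\theta$ is antilinear, reverses products, exchanges barred and unbarred fields, and sends $z$ to $-\bar z$. It satisfies $\theta Q_\pm A=(-1)^{|A|}\bar Q_\pm\theta A$.

For a polynomial $V$, put
$$\Theta^V_\pm=Q_\pm V(\phi),\qquad U^V=Q_+Q_-V=V'F+V''\psi_+\psi_-,\qquad\bar U^V=\bar Q_-\bar Q_+\bar V.$$
We omit the superscript when $V=W$. In §II–III we allow $W=\lambda q\phi^{k+2}-b\phi$, with $\lambda>0$ and $b\in\mathbb C$. The interaction is $e^I$, where $I=\int g(U+\bar U)d^2z$.

### II.2 The Feynman–Kac Density

Let $X$ be the complex free field of unit mass on $\mathbb S$, with expectation $E$. Given a unit tangent vector at $x$, let $y_r$ be the point at chordal distance $r$ in that direction.

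**Lemma II.1.** *For $s>0$ and $p<\infty$ there is $\gamma>0$ such that the following hold, uniformly in $R$ and in $r\le1$.*

a. *The distribution $:\!X(x)^i\bar X(y_r)^j\!:$, on the unit tangent bundle over a unit disc, is bounded in $L^p(C^{-s})$. Replacing $r$ by $0$ changes it by $O(r^\gamma)$. Mollifying its factors at scale $\delta$ changes it by $O(\delta^\gamma)$.*

b. $\|hX^i\|_{L^p(H^{-1/2})}\le C\|h\|_{H^{-1/4}}$.

**Proof.** The covariance of $X$ decays exponentially, and for $d\le1$ it is $-\frac1{2\pi}\log d$ plus a Lipschitz function. By Wick's theorem, testing at scale $\ell$ gives variance $O(\ell^{-\varepsilon})$. For the two differences, the variance has an additional factor $(r/\ell)^{2\gamma}$ or $(\delta/\ell)^{2\gamma}$. Hypercontractivity and Besov embedding give (a).

In (b), the second moment is a quadratic form in $h$. Its kernel is locally $O(d^{-1-\varepsilon})$, with gradient $O(d^{-2-\varepsilon})$, so it gains more than half a derivative. ∎

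At fixed $R$ the same bounds hold for $m$, with constants polynomial in $c$.

Put $P=W'(\phi)$ and $a=W''(\phi)$. Let $M_r(P)$ be the integral over $x$ of the directional average of $P(x)\bar P(y_r)$. Integrating out $F$ and the one divergent fermion loop gives

$$\mathcal V=\lim_{\varepsilon\to0}\Big(M_\varepsilon(P)-\int_\varepsilon^{2R}M_r(a)\frac{dr}{2\pi r}\Big).\tag{II.1}$$

To see that the limit exists, Wick order with respect to $\ell(r)=-\frac1{2\pi}\log r$. Then $M_r(P)=\sum_j\ell^jH_j(r)$ and $M_r(a)=\sum_jj\ell^{j-1}H_j(r)$, where $H_j=\,:\!M_r(P^{(j)})\!:/j!$. Hence

$$\mathcal V=\mathcal V_0-\int_1^{2R}M_r(a)\frac{dr}{2\pi r},\qquad\mathcal V_0=H_0(0)+\sum_{j\ge1}\int_0^1\big(H_j(0)-H_j(r)\big)j\ell^{j-1}\frac{dr}{2\pi r}.\tag{II.2}$$

The last integral converges by Lemma II.1. No counterterm is needed.

Let $S$ be the inverse of the massless Dirac operator $D$, and let $K=-S\,\mathrm{diag}(a,\bar a)$, acting on $H^{1/2}$. Write $\mathsf E$ for integration over the fermions and $F$. With $\Psi=(\psi_+,\bar\psi_-)$, and $\Psi^\dagger$ the other two fermions, we define

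$$\mathsf E\Big(e^I\prod_{i=1}^n\Psi(f_i)\Psi^\dagger(f_i')\Big)=e^{-\mathcal V}\det{}_3(1+K)\,\det\big[-(f_i,(1+K)^{-1}Sf'_j)\big].\tag{II.3}$$

The product of determinants is entire in $K$.

The same formulas apply with independent, position-dependent couplings for the $U^V$ and $\bar U^V$. By (II.2), they are continuous when the couplings converge boundedly and in $H^{1/4}$. Differentiating in a coupling inserts $U^V$. In particular, $F$ is replaced by $-g\bar P$, apart from its contraction $-\delta$ with $\bar F$. To insert $\Theta^V$ we let the test function in (II.3) depend on $\phi$.

The partition function and expectation are

$$Z=\int\mathsf E(e^I)\,dm,\qquad\langle A\rangle_R=Z^{-1}\int\mathsf E(Ae^I)\,dm .$$

They are rotation invariant, and $Z$ depends on $R$ and $W$ only through $RW$. The next bound is of the type introduced by Seiler [12].

**Lemma II.2.** *For $2<p<3$ and small $s>0$, the modulus of (II.3) is at most*
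$$\exp\big(-\mathcal V_0+CR^2+C\|a\|^p_{H^{-s,p}}\big)\prod_iC\|f_i\|_{H^{-1/2}}\|f_i'\|_{H^{-1/2}}.$$

**Proof.** Put $\Lambda=(1+|D|^2)^{1/2}$, and let $\|\cdot\|_p$ denote Schatten norms on operators. The Kato–Seiler–Simon inequality bounds $\|\Lambda^{-z}a\Lambda^{-z}\|_4$ by $C\|a\|_{L^4}$ if $\operatorname{Re}z>\frac14$. It bounds the Hilbert–Schmidt norm by $C\|a\|_{L^2}$ if $\operatorname{Re}z>\frac12$.

In the second bound we can replace $L^2$ by a slightly negative Sobolev space. Indeed, the squared norm is diagonal in spherical harmonics, and a harmonic of degree $j$ couples two spinor modes only if one has degree at least $j/2$. Interpolation gives
$$\|\Lambda^{-1/2}a\Lambda^{-1/2}\|_p\le C\|a\|_{H^{-s,p}}.$$

Let $L=e^{-|D|^2}$, $S_1=(1-L)S$, and $1+T=(1-L)(1+K)$. Then $(1+K)^{-1}S=(1+T)^{-1}S_1$. Both $\operatorname{Tr}L$ and $\log\det(1-L)$ are $O(R^2)$. Traces of odd order in $K$ vanish, so

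$$\det{}_3(1+K)=e^{O(R^2)}\det{}_3(1+T)\exp\iint a(x)\bar a(y)\big(|S_1|^2-|S|^2\big)(x,y),$$

where $|S(x,y)|=1/2\pi d$. Adding the long-range term in (II.2) leaves the kernel $|S_1|^2-|S|^21_{d<1}$. Heat kernel bounds show that it is $O(d^{-1}e^{-cd^2})$. Its quadratic form is bounded on $H^{-s}$, because the Legendre polynomials satisfy $|P_j(\cos\vartheta)|\le C(1+j\sin\vartheta)^{-1/2}$.

Finally, $|\det_3(1+T)|\le\exp(C\|T\|_p^p)$. Minors of order $n$ obey the same bound with a factor $C^n$. To see this, add to $T$ a complex multiple of a partial isometry of rank $n$, and use Cauchy's estimate. ∎

Fix $p>2$ with $pk<2k+2$ and $p<3$.

**Proposition II.3. (Stability)** *Let $\lambda,\lambda^{-1},|b|,\|j\|_\infty\le M$. For small $\varepsilon>0$, with $\phi=X$,*
$$E\exp2\Big(-\mathcal V_0+M\!\int\!:\!|X|^2\!:+\,M\|a\|^p_{H^{-s,p}}+\operatorname{Re}\!\int\! jX+\frac{\varepsilon}{R^2}\Big|\!\int\! X^{k+1}\Big|^2\Big)\le e^{CR^2}.$$

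**Proof.** We use the variational method, as in [13]. The Gibbs principle and Talagrand's inequality [14] give
$$\log Ee^{G(X)}\le\sup_uE\big(G(X+u)-\|u\|_{H^1}^2\big),$$
where the law of $X+u$ is absolutely continuous with respect to that of $X$.

Expand (II.2) in $u$, and localize to $O(R^2)$ unit discs $B$. The leading term is $-2\lambda^2\int|u|^{2k+2}$. For small $\varepsilon$, half of it absorbs the leading part of the last term. By Lemma II.1 and Sobolev multiplication, every other term on $B$ is at most
$$\Xi_B\big(1+\|u\|_{H^{s',2k+2}(B)}\big)^{2k+2-\eta}.$$
Here $\eta>0$ is fixed, $s'$ is as small as we wish, and $\Xi_B$ has all moments. In $H_j(0)-H_j(r)$, the difference falls on either the Wick monomial or a power of $u$. In both cases it yields a factor $r^\gamma$.

Interpolate the norm between $L^{2k+2}$ and $H^1$. The exponent of $H^1$ is $O(s')$. Young's inequality then bounds the term by a small multiple of $\int_B|u|^{2k+2}+\|u\|_{H^1(B)}^2$, plus a power of $\Xi_B$. Sum over $B$. ∎

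Comparison of modes shows that the density of $m$ relative to the law of $X$ is at most $C\exp\int:\!|X|^2\!:$. Thus all the integrals above converge.

### II.3 Positivity

**Proposition II.4.** *If $A$ is built from $\phi,F$, the fermions, and $\Theta_\pm$, with their conjugates, and is supported in $\operatorname{Re}z\ge0$, then $\int\mathsf E(\theta A\,A\,e^I)dm\ge0$.*

**Proof.** By continuity, take the support in the open hemisphere. Switch on the interaction only with a smooth coupling $h$ there, and with its mirror image. Then
$$\mathcal V=\mathcal V_++\mathcal V_--2\operatorname{Re}\beta(a_+,a_-).$$
Here we regard $a_\pm$ as distributions on one hemisphere, and $\beta$ has kernel $1/4\pi^2d(z,-\bar w)^2$.

The kernel $1/(z+\bar w)$ is positive definite. Hence $\beta$ is positive, and the mollified Grassmann integral is reflection positive. Divide out the loop internal to each half, and remove the mollifier. It follows that (II.3) is a positive definite kernel in the data of the two halves.

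The measure $m$ is reflection positive by the Markov property. This proves the inequality when $A$ contains a cutoff bounding $\mathcal V_+$, $\|a_+\|_{H^{-s,p}}$, $\beta(a_+,a_+)$, and an average of $\phi$.

Let $h\to1$ along a sequence for which these quantities converge almost everywhere. This is possible because the kernel of $\beta$, times any power of $\log d(z,w)$, is integrable. Choose the cutoff to bound them along the whole sequence. The Schwarz inequality then bounds $\beta(a_+,a_-)$. Dominated convergence removes first $h$ and then the cutoff. ∎

**Proposition II.5.** *The density $\mathsf E(e^I)$ is nonnegative. For $b\ge0$ and $f_i\ge0$, the moments $\langle\prod\phi^{\epsilon_i}(f_i)\rangle_R$ are nonnegative and nondecreasing in $b$.*

**Proof.** We use a result of Bauerschmidt and Webb [15]. Let $\vartheta$ be $\sqrt{4\pi}$ times the real free field on the plane, with heat kernel regularization and a mass. Let $\zeta$ be bounded with compact support. Divide $E\exp(2\operatorname{Re}\int\zeta:\!e^{i\vartheta}\!:)$ by the exponential of its first two cumulant terms. As first the regularization and then the mass are removed, this quotient stays locally bounded in $\zeta$ and converges to an entire function. Its higher cumulants are the free fermion loops.

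For $\zeta$ a suitable constant multiple of $ga$, the limit is therefore $\det_3(1+K)$. By density, this determinant is always nonnegative.

Now replace $\phi$ by the Gaussian field for the Voronoi finite-volume Laplacian on a $\delta$-net, extended to be constant on cells. This field is ferromagnetic. Set $a=0$ on the cell at infinity. In (II.2), write the $r$-integral as an integral over pairs of points, and use the lattice covariance for the Wick ordering and the factors $\ell^{j-1}$. Up to factors depending on a single $|\phi_x|$, the interaction weight is

$$\exp\Big(2\lambda b\operatorname{Re}\int\phi^{k+1}\Big)\,\det{}_3(1+K)\,\exp\iint_{\text{distinct cells}}\frac{a(x)\bar a(y)}{4\pi^2d^2}.$$

Truncate each $|\phi_x|$. By the result just quoted, the measure is then a limit of models whose interactions are positive combinations of
$$\operatorname{Re}\phi_x\bar\phi_y,\qquad\operatorname{Re}\phi_x^{k+1},\qquad\operatorname{Re}\phi_x^ke^{i\vartheta(y)},$$
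with radial single-spin measures. Ginibre's inequalities, extended to Gaussian angles by Fröhlich and Park [16], state that real parts of monomials have nonnegative means and covariances in such models. This gives the claim on the lattice, and we may remove the truncation.

The lattice covariances converge off the diagonal, and obey logarithmic and Hölder bounds uniformly in $\delta$ [17]. These bounds and the discrete Sobolev inequality are all that the proofs of Lemma II.1.a and Proposition II.3 require. The former gives joint convergence in law of $\phi$, $a$, and $\mathcal V$. The latter gives uniform integrability. So the inequalities pass to the limit. ∎

## III. Ward Identities and the Partition Function

Curvature breaks supersymmetry. In this section we show that the breaking is small on large spheres.

### III.1 A Sum Rule

**Proposition III.1.** *Let $A$ be a product of smeared fields $V,\Theta^V_\pm,U^V$ and their conjugates, possibly times $e^{i\operatorname{Re}V(h)}$. For each supercharge $Q$,*
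$$\int\mathsf E\big((QA+(QI)A)e^I\big)dm=0.\tag{III.1}$$
*Here $Q_+I=\bar\Theta_-(\partial g)$ and $\bar Q_+I=-\Theta_-(\partial g)$, with analogous formulas for $Q_-,\bar Q_-$.*

**Proof.** We prove the identity with a cutoff $\zeta(\phi)$ included in $A$, at first order by order in $I$. Take $\zeta$ smooth, cylindrical, and compactly supported in $c$. Give all couplings compact support in the plane, and convolve every field with one radial mollifier. The identity is then Gaussian integration by parts, since $Q$ preserves the contractions.

If $C_\delta$ is the mollified covariance, the mollified $\mathcal V$ is

$$\sum_j\frac1{(j+1)!}\iint(-\Delta C_\delta^{j+1})(z-w)\,g(z)g(w):\!P^{(j)}(z)\bar P^{(j)}(w)\!:.$$

The kernels converge in the dual of every Hölder space, so this expression converges by Lemma II.1. Green's formula identifies the limit with (II.1), using Euclidean circles in place of chordal ones.

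The two kinds of circle differ by a relative error $O(\varepsilon)$. This error does not affect the limit of $E\,\mathcal V(X+u)$ for smooth deterministic $u$, and these expectations determine a polynomial random variable. So the two limits agree. The remaining loops converge because $K$ converges in Schatten norm. The cutoff at the pole is removed by continuity in the couplings.

Next take $\zeta=\chi(\mathcal N/M)$, where $\chi$ is a bump and $\mathcal N=|c|^2+\mathcal V^2+\|K\|_4^4$. This $\mathcal N$ is a polynomial random variable. By (II.2) and Sobolev multiplication, its gradient lies in $H^{-1/2}$. Conditioning on finitely many harmonics approximates both $\mathcal N$ and its gradient, so the identity extends to this $\zeta$.

On the support of $\zeta$ we can sum the series in $I$, because $\det_3(1+K)=\det_4(1+K)$. Finally let $M\to\infty$, using Lemma II.2 and Proposition II.3. ∎

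**Proposition III.2.** *The function $Z$ is nonincreasing in $R$. When $Z>0$, there is a positive measure $f$, written as a density relative to area, such that*
$$\langle\bar\Theta_-(w)\Theta_-(0)\rangle_R=-\frac{f(w)}{2\pi\bar w},\qquad R\,\partial_R\log Z=-2f(\mathbb S).\tag{III.2}$$
*The analogous statement holds for $\Theta_+$.*

**Proof.** The argument applies equally to unnormalized expectations. By Lemma II.1.b, the two-point form is bounded on $H^{-1/4}$. It is also rotation invariant, so (III.2) defines a distribution $f\in H^{-3/4}$.

Reflection positivity, applied to approximate delta functions, gives $f\ge0$ away from the poles. Test functions vanishing near the poles are dense in the positive cone of $H^{3/4}$. Hence $f$ is a positive measure.

Apply (III.1) with $Q=Q_+$ and $A=\Theta_-$. Since $\partial g=-\bar zg^2/2R^2$, we obtain $\langle U(0)\rangle=-f(\mathbb S)/4\pi R^2$. Also $R\partial_R\log Z=\langle I\rangle$, which gives the result. ∎

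### III.2 Localization

**Proposition III.3.** *For $W=q\phi^{k+2}-b\phi$, we have $Z>0$, and $\log Z=o(R)$ as $R\to\infty$.*

**Proof.** Scale to $R=\frac12$. Put $Y=\int g^2(W+\bar W)d^2z$, and
$$[A]=\int\mathsf E(Ae^{I+2iY})dm,\qquad\zeta(\lambda,b)=[1].$$
Proposition II.5 gives $|\zeta|\le Z$. We first prove that, as tempered distributions in $b$,

$$\zeta(\lambda,b)=c_0\int_{\mathbb C}e^{4\pi i\operatorname{Re}W(\sigma)}d^2\sigma,\qquad c_0\ne0.\tag{III.3}$$

Gomis and Lee [18] obtained this formula by a formal argument.

*The differential equations.* Rotating (III.1) shows that it also holds for $\bar zQ_-$. The derivation $\mathcal Q=\bar Q_++i\bar zQ_-$ annihilates $I+2iY$, because $\partial g=-2\bar zg^2$ and $\bar\partial(\bar zg)=2g^2$. Hence $[\mathcal QA]=0$. Since $\mathcal Q\Theta_+^V=\partial V-i\bar zU^V$, rotation invariance gives $[U^V]=0$.

The field $\sigma=\phi(g^2/\pi)-iF(g/2\pi)$ is $\mathcal Q$-closed, and $\frac i{2\pi}\partial_b$ inserts it. Let $w_\delta$ be $g/2\pi\bar z$, cut off smoothly at $|z|\sim\delta$. Then $\sigma_\delta=\sigma-\mathcal Q\psi_+(w_\delta)$ is also closed, so $[V(\sigma_\delta)]=[V(\sigma)]$.

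Now $\sigma_\delta$ is a mollification of $\phi(0)$, plus $F$ tested against a bounded function on a disc of radius $O(\delta)$. Average over rotations and let $\delta\to0$. We obtain
$$[V(\sigma)]=\pi^{-1}\Big[\int g^2V(\phi)\Big].$$
Together with the conjugate identities, this gives

$$[W'(\sigma)]=[\bar W'(\bar\sigma)]=0,\qquad\partial_\lambda\zeta=2\pi iq\,[\sigma^{k+2}+\bar\sigma^{k+2}].\tag{III.4}$$

*Temperedness.* By Proposition III.2, $Z(W)\le Z(sW)$ for $s=1/(1+|b|)$. The density for $sW$ is at most $Ce^{s^2G}$, where
$$G=-\mathcal V|_{b=0}+C\|a\|^p_{H^{-s',p}}+\varepsilon\Big|\int\phi^{k+1}\Big|^2$$
and $s'>0$ is small. The proof of Proposition II.3 shows that $e^{G+|c|^2}$ is integrable. Since $e^{s^2G}\le e^{-s^2|c|^2}(1+e^{G+|c|^2})$, we get $Z\le C(1+|b|)^2$.

We may therefore Fourier transform (III.4) in $b$. The resulting first-order equations give (III.3), with $c_0$ independent of $\lambda$.

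*Nonvanishing.* Integrate $\zeta$ against $e^{-\tau|b|^2}$, with $\tau$ large. The $b$-integral is Gaussian. It produces the factor
$$\exp\frac{\big(\lambda\int\phi^{k+1}-2\pi i\bar c\big)\big(\lambda\int\bar\phi^{k+1}-2\pi ic\big)}{\pi+\tau}.$$
The domination just used applies, with $\lambda$ in place of $s$. As $\lambda\to0$, the integral tends to a positive Gaussian integral in $c$. Hence $c_0\ne0$.

*The lower bound.* Radius $R$ corresponds to $\lambda W$ with $\lambda=2R$, where $W$ is now as in the statement. Let $Z(\beta)$ be the partition function for $\lambda W-\sqrt\lambda\,\beta\phi$. Let $\sigma_0$ be a critical point of $W$.

Test (III.3) against $\chi(\beta)e^{4\pi i\sqrt\lambda\operatorname{Re}\beta\sigma_0}$, where $\chi$ is a bump supported in $|\beta|\le\eta$. Substitute $\sigma=\sigma_0+u/\sqrt\lambda$. Up to a phase, the result is asymptotic to a constant times
$$\lambda^{-1}\int e^{2\pi i\operatorname{Re}W''(\sigma_0)u^2}\hat\chi(u)\,d^2u,$$
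which is nonzero for small $\eta$. Thus $Z(\beta)\ge c_\eta/\lambda$ for some $|\beta|\le\eta$.

The function $\log Z(\beta)+\pi\lambda|\beta|^2$ is convex, by Hölder's inequality. Also $Z(2\beta)\le C$ and $Z(0)\le C$, by Proposition III.2. Therefore
$$C\ge\log Z(0)\ge-2\pi\eta^2\lambda-O(\log\lambda).$$
Since $\eta$ is arbitrary, the proof is complete. ∎

From now on $\lambda=1$ and $b\in\{0\}\cup\{2^{-i}:i\ge0\}$. By Propositions III.2 and III.3, there is a set of radii of density one on which

$$f(\mathbb S)=o(R)\quad\text{for each such }b.\tag{III.5}$$

This is the set in Theorem I.1.

## IV. The Infinite-Volume Limit

### IV.1 Local Bounds by Random Folding

An *elementary* observable is a polynomial in smeared $\phi,\bar\phi$ and fermions. We measure it in two ways.

- Write $A$ as a combination of products of fields with test functions bounded by one. Let $[A]_\infty$ be the least total weight of such a combination.
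- Write $A$ as a polynomial in the fermions, with coefficients that are polynomial functions of $\phi$ valued in projective tensor powers of $H^{-1/2}$. Let $[A]_2$ be the sum of their $L^2$ norms for the free field $X$. We allow ourselves first to apply the Dirac equation inside the disc that carries $A$.

**Proposition IV.1.** *Let $A_1,\dots,A_n$ be elementary observables of bounded degree, in disjoint discs of a fixed radius. For $0<\eta<1$ and large $R$,*
$$|\langle A_1\cdots A_n\rangle_R|\le C\prod_i[A_i]_2^{1-\eta}[A_i]_\infty^{\eta}.$$
*The constant is independent of $R$, of $b$, and of the positions of the discs.*

**Proof.** Normalize $[A_i]_\infty=1$. A *configuration* is a product of three kinds of factor: intact rotated or reflected copies of the $A_i$ in disjoint discs, single fermions, and an exponential of a bounded linear source. The single fermions have test functions bounded by one, with supports of bounded diameter. The last two kinds are supported outside the intact discs.

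Suppose there are $n_i$ copies of $A_i$ and $n_0$ single fermions. Then

$$\log|\langle\text{configuration}\rangle_R|\le CR^2+Cn_0+\sum_in_i\big(C+\log[A_i]_2\big).\tag{IV.1}$$

This follows from Lemma II.2, Propositions II.3 and III.3, and the checkerboard estimate. The latter says that $E\prod|G_j|\le\prod\|G_j\|_{L^M}$ if the $G_j$ depend on Gaussian subspaces whose projections sum to at most $M$ [19]. For disjoint discs of fixed radius, $M$ is independent of $R$.

Choose a hemisphere uniformly at random, and *fold* the configuration as follows.

1. Expand each intact copy whose disc meets the boundary. By Cauchy's formula, it is an average of products of single fermions and bounded sources.
2. Split each single fermion that meets the boundary into two terms.
3. Keep the largest term, and apply the Schwarz inequality of Proposition II.4.

The new configuration is the part in the chosen hemisphere, together with its mirror image. On average, the logarithm of the old expectation is at most that of the new one, plus $\log2$ for each split fermion. Sources stay bounded.

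Reflection preserves the mean number of factors of each kind, and a given factor meets the boundary with probability $O(1/R)$. Perform $j=\lfloor\eta'R\rfloor$ folds, with $\eta'$ small. The mean total cost of splitting is bounded. At the end, $n_0$ has bounded mean, and each $n_i$ has mean between $1-\eta$ and $1$.

The final configuration equals $1$ unless the image of the composite folding map meets one of the original discs. By (IV.1), it suffices to show that this has probability $O(R^{-2})$.

The folds are independent and identically distributed, so we may compose them in the reverse order. Suppose the current image lies in a cap of radius $r$. Folds do not increase this radius. Two nearly perpendicular folds passing near the center reduce it to $0.9r$. Each fold meets the cap with probability at least $cr/R$, so this reduction occurs with probability at least $c$ in any $\lceil CR/r\rceil$ consecutive folds.

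Summing over the scales, the final radius exceeds $r$ with probability at most $Ce^{-cjr/R}$. Its second moment is therefore bounded. The position of the image is rotation invariant in law, which gives the required probability. ∎

Call an observable *tame* if elementary observables with $[\,\cdot\,]_\infty\le\delta^{-M}$ approximate it within $\delta^\gamma$ in $[\,\cdot\,]_2$, uniformly in $R$. Apply Proposition IV.1 to dyadic differences. It shows that tame expectations are bounded, and that the approximation is uniform in $R$.

Similarly, suppose a family depends on a scale $r\le1$, with constants polynomial in $1/r$. Then a power bound on $[\,\cdot\,]_2$ holds for its expectations, with a loss $r^{-\varepsilon}$.

Define
$$\mathcal K=\,:\!\phi\bar\phi\!:,\qquad J=2\pi\psi_+\bar\psi_+,\qquad\tilde J=2\pi\psi_-\bar\psi_-.$$
A subscript $\delta$ means that each factor is mollified radially at scale $\delta$.

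**Lemma IV.2.**

a. *Products of smeared $\phi^j$, $\phi^j\psi_\pm$, $\mathcal K$, $F$ and their conjugates are tame. In a product of one $F$ with elementary fields, the region where $F$ is within distance $s$ of another field contributes $o(1)$ as $s\to0$.*

b. *The fields $J,\tilde J$ are tame away from other insertions. For $\delta,\delta'\ll|x-y|\le1$,*
$$[J_\delta(x)J_{\delta'}(y)-(x-y)^{-2}]_2\le C/|x-y|.$$

c. *The integral $\frac1{2\pi i}\oint(J\,dz+\tilde J\,d\bar z)$ measures the enclosed axial charge.*

**Proof.** Part (a) follows from Lemma II.1.

For (b), use the Dirac equations $\bar\partial\psi_+=g\bar a\bar\psi_-$ and $\bar\partial\bar\psi_+=-ga\psi_-$, which hold up to contractions. Test them against $\chi(z)/(z-x)$, where $\chi=1$ near $x$. This replaces a fermion at $x$ by free contractions and smeared fermions.

The new test functions are smooth, or are multiples of $a\chi/(z-x)$ or $\bar a\chi/(z-x)$. The latter lie in $H^{-s,3/2}\subset H^{-1/2}$, with norm at most $C\|a\|_{C^{-s}}$. Their mollified versions converge at a power rate. The self-contraction of $J_\delta$ vanishes by symmetry. This proves (b).

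For smooth $a$, part (c) is the conservation law of the Dirac equation. The same representation extends it by continuity to $a\in C^{-s}$. ∎

### IV.2 Restoration of Supersymmetry

Take radii satisfying (III.5). Pass to a subsequence on which, for every $b$, the expectations of all polynomials in $\phi,\psi_\pm,F$ and their conjugates converge. The test functions are smooth and compactly supported. Denote the limit by $\langle\,\cdot\,\rangle$.

**Proposition IV.3.** *The limit is Euclidean covariant and reflection positive, and $\langle QA\rangle=0$ for all four supercharges.*

**Proof.** Euclidean motions are limits of rotations of $\mathbb S$. This and Proposition II.4 give the first two statements.

By (III.1), $\langle Q_+A\rangle_R=-\langle\bar\Theta_-(\partial g)A\rangle_R$. The test spinor $\partial g$ has invariant length at most $1/R$. Split it among unit discs. The discs near $A$ contribute $O(1/R)$, by Lemma IV.2.

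There are $O(n_r)$ discs at geodesic distance about $r$, where $n_r-1$ is the circumference at that distance. Let $f_r$ be the $f$-mass of a corresponding annulus of bounded width. Apply the Schwarz inequality across the circle midway between a disc and $A$. By (III.2) and Proposition IV.1, that disc contributes at most $CR^{-1}(f_r/rn_r)^{1/2}$.

Since $n_r\le Cr$, the sum is at most $C(f(\mathbb S)/R)^{1/2}$. This tends to zero by (III.5). The other supercharges are treated in the same way. ∎

For $A$ in the right half-plane, put $\|A\|^2=\langle\theta A\,A\rangle$. The Ward identities say that $-\bar Q_\pm$ is adjoint to $Q_\pm$. Hence

$$\|Q_+A\|^2+\|\bar Q_+A\|^2=-\langle\theta A\,\partial A\rangle,\qquad\|Q_-A\|^2+\|\bar Q_-A\|^2=-\langle\theta A\,\bar\partial A\rangle.\tag{IV.2}$$

## V. Dihedral Monotonicity

Let $n\ge4$ be a power of two. Let $A$ have definite parity and be supported in a sector $\Sigma$ of angle $2\pi/n$. Successive reflections in the walls produce observables $A_1=A,A_2,\dots,A_n$. Define

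$$\mathcal D=\langle A_1\cdots A_n\rangle,\qquad\|A\|_\Sigma=|\mathcal D|^{1/n}.$$

The chessboard estimate [20] states that $|\langle\prod B_j\rangle|\le\prod\|B_j\|_{\Sigma_j}$ for observables in the $n$ sectors, and that $\|\cdot\|_\Sigma$ is a seminorm.

If $A$ is supported within distance $r$ of a marked center, let $\|A\|_{n,r}$ be the supremum of $\|A\|_\Sigma$ over sectors containing that disc. It is nonincreasing in $r$.

**Theorem V.1.** *The supremum may be restricted to sectors circumscribed about the disc. Moreover:*

a. **(Spin)** *If $A$ has spin $s$ about its center, then $r^{|s|}\|A\|_{n,r}$ is nonincreasing.*

b. **(Supercharges)** $\|QA\|_{n,2r}\le C_nr^{-1/2}\|A\|_{n,r}$.

c. **(Products)** *Given $n$, $m$, and $c>0$, there are $n'$ and $\varepsilon>0$ with the following property. Suppose $x_1,\dots,x_m$ lie within $r/2$ of a center and are $cr$-separated, and $B_i$ is supported within $\varepsilon r$ of $x_i$. Then $\|\prod B_i\|_{n,r}\le\prod\|B_i\|_{n',\varepsilon r}$.*

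**Proof.** We may work where $\mathcal D\ne0$. The mirrors bound $n$ half-planes $H$, with inner unit normals $\nu_H\in\mathbb C$. Let $X_H$ be the product of the $A_j$ in $H$, so that $|\mathcal D|=\|X_H\|^2$. Let $z_j$ be the translation parameter of $A_j$. By (IV.2), the numbers

$$p_H=-\sum_{j\in H}\nu_H\,\partial_{z_j}\log\mathcal D,\qquad\tilde p_H=-\sum_{j\in H}\bar\nu_H\,\partial_{\bar z_j}\log\mathcal D$$

are nonnegative, and $\|QX_H\|^2\le2(p_H+\tilde p_H)|\mathcal D|$.

If $e_j$ is the unit bisector of the $j$-th sector, then $\sum_{H\ni j}\nu_H=e_j/\sin(\pi/n)$. Move $A$ by a distance $t$ in the direction of the bisector. Then

$$-\frac d{dt}\log|\mathcal D|=\sin(\pi/n)\sum_H(p_H+\tilde p_H)\ge0.\tag{V.1}$$

If we sum over every second mirror only, the normals add up to a vector along a wall. So moving $A$ outward parallel to either wall also decreases $|\mathcal D|$. Thus $\|A\|_\Sigma$ decreases when $\Sigma$ is replaced by a translate containing it. This proves the first assertion.

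For (a), put the center at $te_1$. Rotation invariance about the apex gives
$$t\sin(\pi/n)\Big|\sum_H(p_H-\tilde p_H)\Big|=n|s|.$$
By (V.1), $-t\frac d{dt}\log|\mathcal D|\ge n|s|$, as required.

For (b), form $\mathcal D$ from $QA$, and put $u(t)=|\mathcal D|^{1/n}$. Write $\mathcal D=\langle(QA)XA'Y\rangle$, where $A'$ occupies the opposite sector. Since $A'$ is a rotated copy of $QA$, we have $QA'=0$. The Ward identity gives
$$u^n\le|\langle A\,Q(XA')\,Y\rangle|+|\langle AX\,Q(A'Y)\rangle|.$$

Both $XA'$ and $A'Y$ fill half-planes. The Schwarz inequality, the chessboard estimate, and (V.1) give
$$u^n\le C_n\|A\|_\Sigma\,u^{n/2-1}\big(-u^{n-1}u'\big)^{1/2}.$$
Thus $(u^{-2})'\ge c_n\|A\|_\Sigma^{-2}$. Integration proves (b).

For (c), the reflected configuration has $nm$ centers, with mutual distances comparable to $r$. A generic apex and a large $n'$ place discs of radius $\varepsilon r$ about them in distinct sectors. Compactness makes $n'$ and $\varepsilon$ uniform. Apply the chessboard estimate. ∎

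We write "$A\prec\alpha$ at scale $r$" if $\|A\|_{n,r}\le C_n\alpha$ for every $n$.

The theorem extends to limits in these seminorms. In particular, it applies to the fields of Lemma IV.2 and to all their descendants under the supercharges. Part (b) bounds derivatives of every order without requiring more regularity of the test function. A delta function is a finite sum of derivatives of $C^m$ functions with small support. So these fields have smooth correlations at distinct points, and the theorem applies to them at points.

When a smeared field is too wide for part (c), we resolve it into point fields. For $r\le1$, Lemma IV.2 gives

$$\phi,\mathcal K\prec r^{-\varepsilon},\qquad J,\tilde J\prec r^{-1-\varepsilon}\qquad\text{at scale }r,\tag{V.2}$$

uniformly in $b$.

## VI. The Critical Exponent

### VI.1 The Upper Bound

Define
$$\mathcal Y=2\pi Q_+\bar Q_+\mathcal K=\lim_{\delta\to0}\big(J_\delta+2\pi\phi_\delta\,\partial\bar\phi_\delta\big),\qquad\mathcal J=J-q\mathcal Y.$$
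The spin one field $\mathcal J$ is Witten's current [3]. Apply $\bar Q_-$ to the mollified fields, and use $\bar F=-P$ and Lemma IV.2. We find $\bar Q_-J=2\pi P\psi_+$ and $\bar Q_-\mathcal Y=2\pi Q_+(\phi P)$. Hence

$$\bar Q_-\mathcal J=-2\pi(1-q)\,b\,\psi_+.\tag{VI.1}$$

We also need a point-split form of $\phi^{k+1}$. Choose smooth probability densities $f_1,\dots,f_{k+1}$ with disjoint supports in the unit disc. Let $O_r(x)$ be the average of
$$\prod_i\int f_i(z)\phi(x+rz)\,d^2z$$
over simultaneous rotations of the $f_i$. Then

$$r\partial_rO_r=\bar Q_+B_r^++\bar Q_-B_r^-.\tag{VI.2}$$

Here $B_r^+$ is obtained by replacing each $\phi$ in turn by $\frac12rz\,\psi_+$, and $B_r^-$ by using $\frac12r\bar z\,\psi_-$. These operators have spin of modulus $\frac12$. For a smooth $h$, Lemma IV.2 gives $O_r(h)\to\phi^{k+1}(h)$ as $r\to0$.

**Theorem VI.1.** *At $b=0$, and at every scale $r>0$,*
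$$\phi\prec r^{-q},\qquad\psi_\pm\prec r^{-q-1/2},\qquad F\prec r^{-q-1}.$$

**Proof.** By Theorem V.1.b and (V.2), it suffices to treat $\phi$ for $r\ge1$.

First take $b>0$. The spin rule gives $\mathcal J\prec r^{-1}$, uniformly in $b$. By (VI.1), $\psi_+\prec b^{-1}r^{-3/2}$. Hence $\partial\phi=\bar Q_+\psi_+\prec b^{-1}r^{-2}$. Parity gives the same bound for $\bar\partial\phi$. Integrating along the bisector of a sector, we obtain

$$\|\phi\|_{n,r}\le\|\phi\|_{n,\infty}+\frac{C_n}{br}.\tag{VI.3}$$

We next compute $\|\phi\|_{n,\infty}$. Dilate a configuration of $i$ fields $\phi$ and $j$ fields $\bar\phi$ to infinity. By the gradient bound, its expectation tends to a number $m_{ij}$ that does not depend on the configuration.

Let $\int h=1$. By (VI.2) and $\phi^{k+1}=b-\bar Q_-\bar\psi_+$, the observable $O_r(h)-b$ is a limit of sums of $\bar Q$-exact terms. Hence $\|O_r(h)-b\|_{n,t}\to0$ as $t\to\infty$ with $r$ fixed. The gradient bound also gives $r\partial_rO_r\prec C_b/r$. So the same conclusion holds with $r=\varepsilon t$.

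It follows that $m_{i+k+1,j}=m_{i,j+k+1}=b\,m_{ij}$. Reflection positivity, applied to split products of the types $\phi^{j-1}$ and $\phi^j\bar\phi$, shows that $m_{jj}$ is log-convex. Since $m_{00}=1$, these facts force $m_{jj}=b^{2j/(k+1)}$. Thus $\|\phi\|_{n,\infty}=b^{1/(k+1)}$.

By Proposition II.5, the norm $\|\phi\|_{n,r}$ at $b=0$ is at most its value at any $b>0$. By (VI.3), it is therefore at most
$$b^{1/(k+1)}+\frac{C_n}{br}.$$
Choose a dyadic $b$ comparable to $r^{q-1}$. Both terms are then $O(r^{-q})$. ∎

### VI.2 The Normalization Identity

From now on $b=0$. Let $h$ be a smooth probability density at scale $t$. Let $\chi$ be a smooth cutoff at scale $Lt$, equal to one for $|z|\le Lt$. Define
$$\mathcal S=F(\chi)\,O_t(h).$$
Since $(k+2)q=1$, this observable is dimensionless under the scaling of Theorem VI.1.

**Proposition VI.2.** *For $t\ge1$, large $L$, and $T\ge CL$,*
$$\mathcal S+1\prec L^{-q}+C_LT^{-1/2}\quad\text{at scale }Tt.$$

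**Proof.** The contraction $\langle F\bar F\rangle=-\delta$ gives
$$F(\chi)\phi^{k+1}(h)+1=-F(\chi)\bar F(h).$$
Use $\bar F=\bar Q_-\bar\psi_+$ and (VI.2). We obtain

$$\mathcal S+1=\sum_\pm\Big(\bar Q_\pm\big(F(\chi)B^\pm\big)-\big(\bar Q_\pm F(\chi)\big)B^\pm\Big),\tag{VI.4}$$

where
$$B^+=\int_0^tB_r^+(h)\frac{dr}r,\qquad B^-=\int_0^tB_r^-(h)\frac{dr}r-\bar\psi_+(h).$$
The estimates below also justify the lower limit $r=0$.

By the product and spin rules, $B_r^\pm(x)\prec r^qs^{-1/2}$ at scales $s\ge Cr$. The factor $\bar Q_\pm F(\chi)$ is a fermion tested against $\nabla\chi$. Its points are at distance of order $Lt$ from $x$, and their total size is $(Lt)^{1/2-q}$. So the second term of (VI.4) is
$$\prec\int_0^t\Big(\frac r{Lt}\Big)^q\frac{dr}r+(Lt)^{-2q}\le CL^{-q}.$$

For the first term, we claim that $F(\chi)B^\pm\prec C_Lt^{1/2}$ at scale $CLt$. Decompose $F$ into radial dyadic annuli about $x$. An annulus of radius $s\ge Cr$, multiplied by $B_r^\pm(x)$, is $\prec s^{1/2-q}r^q$.

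Inside radius $Cr$, resolve $B_r^\pm$ into points, and use annuli of radius $s\ll r$ about each point. Such an annulus times $\phi$ is $\prec s^{1-2q}$. Times a fermion, it is $\prec s^{1/2-2q}$ at scale $s$. This product has spin $\pm\frac12$, so it is $\prec s^{1-2q}r^{-1/2}$ at scale $r$.

Both bounds are summable in $s$, because $2q<1$. Lemma IV.2.a excludes a contact term. The term $F(\chi)\bar\psi_+(h)$ is treated in the same way. Summing over $s$ and integrating over $r$ proves the claim. Theorem V.1.b completes the proof. ∎

## VII. Superconformal Symmetry

### VII.1 Scaling Limits

Replace each field $\Phi(x)$ by $t^\Delta\Phi(tx)$. Take $\Delta=q$ for $\phi,\bar\phi$, take $\Delta=1$ for $J,\tilde J$, and take $\Delta=0$ for $\mathcal K$. Each supercharge adds $\frac12$.

By Theorems V.1 and VI.1, all correlations and their derivatives are locally bounded at distinct points as $t\to\infty$. Fix a subsequential limit. Reflection positivity, the Ward identities, and Theorem V.1 persist.

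Say that a field has *dimension* $\Delta$ if it is $\prec r^{-\Delta}$ at every scale $r$. We identify a field with zero if all its correlations vanish.

**Lemma VII.1.**

a. *A field with $\langle\theta\Phi\,\Phi\rangle=0$ is zero.*

b. *A field with spin $s$ and dimension $\Delta<|s|$ is zero.*

c. *If $A$ has spin $s\ge0$, then every limit of $t^sA(tx)$ is annihilated by $Q_-$, $\bar Q_-$, and $\bar\partial$. If $s=0$, it is annihilated by all supercharges.*

**Proof.** A line separates any vertex of a regular polygon from the others. So the Schwarz inequality gives $\|\Phi\|_{n,r}=0$, which proves (a).

Part (b) follows from the spin rule, by letting the smaller radius tend to zero.

In (c), the two-point function of $A$ is $z^{-2s}c(|z|)$, and (IV.2) shows that $c$ is nonincreasing. In the limit $c$ is constant. Apply (IV.2) and part (a). ∎

Thus $J$ is holomorphic, $\tilde J$ is antiholomorphic, and $\mathcal Y=0$ in the limit.

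For a holomorphic field $\mathcal W$ with spin and dimension $s$, define
$$\mathcal W_m\Phi(0)=\oint\frac{dz}{2\pi i}\,z^{m+s-1}\mathcal W(z)\Phi(0).$$
The contour may have any radius. So the product rule shows that $\mathcal W_m$ lowers both dimension and spin by $m$. By Lemma VII.1.b, the result is zero if its weight, half the sum of dimension and spin, is negative.

All poles therefore have finite order. Contour deformation gives the commutator and skew-symmetry formulas of a vertex algebra [21]. Holomorphic and antiholomorphic fields have no mutual poles, as one sees by differentiating the highest pole. By Lemma IV.2.c, $J_0-\tilde J_0$ is the axial charge.

### VII.2 The Central Charge

**Proposition VII.2.** *The field $J_1J$ equals the constant $\kappa=1-2q$.*

**Proof.** This is a form of the anomaly argument in [3]. Work first before scaling. By (VI.1), $\bar Q_-\mathcal J=0$, so $\bar\partial\mathcal J=\bar Q_-Q_-\mathcal J$. Hence the correlations of $\mathcal J$ with itself are holomorphic. By rotation covariance they are homogeneous. They therefore equal their scaling limits, which are the correlations of $J$.

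We evaluate them at short distance. Smear two fields over discs of radius $\varepsilon r$ about $0$ and $r$, and let $r\to0$. We compute at scale one.

- Lemma IV.2.b gives $r^2JJ\to1$.
- The product $\mathcal Y\mathcal Y$ is $Q_+$ applied to an operator that is $\prec r^{-3/2-\varepsilon}$, by (V.2). So $r^2\mathcal Y\mathcal Y\to0$.
- For the mixed term, put $\delta=r^{3/2}$. The smeared difference $\mathcal K-\mathcal K_\delta$ is $\prec r^\gamma$ at scale $r$, for some $\gamma>0$. So we may replace $\mathcal Y$ by $J_\delta+2\pi\phi_\delta\partial\bar\phi_\delta$. The second term contributes $O(\delta^{-1-\varepsilon})=o(r^{-2})$, by Proposition IV.1. Hence $r^2J\mathcal Y\to1$.

Thus $r^2\mathcal J\mathcal J\to1-2q$. In the scaling limit, $J_1J$ consequently has one-point function $\kappa$ and two-point function $\kappa^2$. Apply Lemma VII.1.a to $J_1J-\kappa$. ∎

Define $G^-=Q_+J$ and $G^+=-\bar Q_+J$. Define $T$ by $2T+\partial_zJ=\bar Q_+G^-$, and let $L_m$ be its modes.

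**Proposition VII.3.** *These fields satisfy the $N=2$ relations with $c=3\kappa$. In particular,*
$$[J_m,G^\pm_r]=\pm G^\pm_{m+r},\qquad\{G^+_r,G^-_s\}=2L_{r+s}+(r-s)J_{r+s}+\kappa(r^2-\tfrac14)\delta_{r+s,0}.$$
*Also $G^-_{-1/2}=Q_+$, $G^+_{-1/2}=\bar Q_+$, and $L_{-1}=\partial_z$.*

**Proof.** The charge $Q_+$ annihilates $\tilde J$ and has axial charge $-1$. So $G^-_{-1/2}=[Q_+,J_0]=Q_+$, and likewise $G^+_{-1/2}=\bar Q_+$.

Apply these charges to $J_1J=\kappa$. Skew-symmetry gives $J_1G^\pm=0$, and hence the first relation. Commuting $\{G^\pm_{-1/2},G^\pm_s\}=0$ with $J_m$ gives $\{G^\pm_r,G^\pm_s\}=0$.

Put $\mathcal T=\bar Q_+G^-$. Its residue acts as $\{\bar Q_+,Q_+\}=2\partial_z$. The field $J_2\mathcal T$ is a holomorphic scalar, so its derivative vanishes. Skew-symmetry therefore gives $\partial_z(J_1\mathcal T-2J)=0$. A constant field of positive dimension is zero, so $J_1\mathcal T=2J$.

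Commuting with $J_1$ now yields $G^+_{1/2}G^-=2J$ and $G^+_{3/2}G^-=2\kappa$. This is the second relation. The relations involving $L_m$ follow from the Jacobi identity. ∎

### VII.3 The Null Vector

**Lemma VII.4.** *For any product $X$ of fields, $\langle G^\pm(z)X\rangle=O(z^{-3})$ as $z\to\infty$.*

**Proof.** The Schwarz inequality gives $O(|z|^{-3/2})$. So we need only exclude a term $z^{-2}$. Such a term comes from the component $X'$ of $X$ with spin $\frac12$ and axial charge $e=\mp1$.

Take a second scaling limit, adjoining $\xi=\lim t^{1/2}X'$. This is possible by the spin rule. By Lemma VII.1, $\xi$ is holomorphic of weight $\frac12$, and $J_0\xi=e\xi$. The coefficient in question is $z^2\langle G^\pm(z)\xi(0)\rangle$.

Put $\xi'=J_{-1}\xi-e\,\partial_z\xi$, so that $J_1\xi'=(\kappa-1)\xi$. A correlation of $J$ is the sum of its polar parts. For mirror points at distance $r$, this gives
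$$\langle\theta\xi\,\xi'\rangle=0,\qquad\langle\theta\xi'\,\xi'\rangle=(\kappa-1)r^{-2}\langle\theta\xi\,\xi\rangle.$$
Since $\kappa<1$, reflection positivity forces $\xi=0$. ∎

Thus correlations are invariant under $G^\pm_{\pm1/2}$, and hence under $J_0$, $L_0$, and $L_{\pm1}$.

**Proposition VII.5.** *The field $\phi$ is primary, with $2L_0\phi=J_0\phi=q\phi$. Moreover,*
$$G^-_{-3/2}\psi_+=0,\qquad G^+_{-3/2}\bar\psi_+=0.$$

**Proof.** Positive modes annihilate $\phi$, because $q/2<\frac12$.

Let $\Phi=(L_0-q/2)\phi$, and put $u(\tau)=e^{2q\tau}\langle\bar\phi(0)\phi(e^\tau)\rangle$. In a two-point function of scalars annihilated by $L_1$, invariance under $L_1$ shows that $L_0$ acts on either factor as $-\frac14\partial_\tau$. Hence
$$u''=16e^{2q\tau}\langle\theta\Phi\,\Phi\rangle\ge0.$$
By Theorem VI.1, $u$ is bounded on the real line. A bounded convex function is constant, so $\Phi=0$. The equation $\bar Q_+\phi=0$ then gives $J_0\phi=2L_0\phi$.

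Set
$$\nu=(L_{-1}+J_{-1})\psi_+-qG^-_{-3/2}\phi.$$
The algebra gives $G^\pm_{1/2}\nu=0$ and
$$J_1\nu=(\kappa-1+2q)\psi_+=0.$$
These modes generate all positive modes, so $\nu$ is primary.

The field $\theta\nu$ is a descendant of $\bar\phi$. Deforming its contours onto $\nu$ reduces $\langle\theta\nu\,\nu\rangle$ to derivatives of $\langle\bar\phi\,\nu\rangle$ and $\langle\bar\psi_+\nu\rangle$, with rational coefficients. These two functions vanish, since the fields are annihilated by $L_1$ and have different weights. Thus $\nu=0$.

Finally, $G^-_{-1/2}\nu=(1+q)G^-_{-3/2}\psi_+$. Reflection gives the conjugate relation. ∎

The same arguments apply to $\tilde J$. This proves Theorem I.1.b, once we show that $\phi\ne0$.

## VIII. Identification of the Limit

### VIII.1 The KZ Equations

Start with $\prod_a\phi^{\epsilon_a}(x_a)$. If $n_a=1$, apply $Q_+$ or $\bar Q_+$ to the $a$-th factor, according as $\epsilon_a=+1$ or $-1$. If $n_a=0$, leave it unchanged. Define $\tilde n_a$ in the same way, using $Q_-$ and $\bar Q_-$. Order all the $+$ charges to the left of the $-$ charges, and call the expectation $\mathcal C(n,\tilde n)$.

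Put $e_a=\epsilon_an_a$ and $m_a=\epsilon_a-2e_a$, and likewise with tildes. Then

$$\Psi_{m,\tilde m}=(2q)^{-\sum(n_a+\tilde n_a)/2}\prod_{a<b}(x_a-x_b)^{-e_ae_b}(\bar x_a-\bar x_b)^{-\tilde e_a\tilde e_b}\;\mathcal C(n,\tilde n)$$

is single valued. The product cancels the fermionic exchange signs.

**Proposition VIII.1.** *The function $\hat\Psi=\prod_{a<b}|x_a-x_b|^{q\epsilon_a\epsilon_b}\Psi$ belongs to $\mathcal E_N$.*

**Proof.** We suppress $\tilde m$. Invariance under $J_0$ shows that $\Psi_m=0$ unless $\sum m_a=0$. Propositions VII.3 and VII.5 give

$$\begin{aligned}G^-(z)\phi(0)&=\psi_+/z+O(1),&G^-(z)\psi_+(0)&=O(z),\\G^-(z)\bar\psi_+(0)&=2q\bar\phi/z^2+2\partial_z\bar\phi/z+O(1),&G^-(z)\bar\phi(0)&=O(1).\end{aligned}$$

Take a configuration with $\sum m_a=2$. Insert $G^-(z)$, and include it in the product defining $\Psi$ as a point with $e=1$. By Lemma VII.4, the result is $O(z^{-2})$ at infinity. Its only poles are simple, at the points with $m_a=+1$. Up to a common constant, it therefore equals

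$$\sum_{a:\,m_a=+1}\frac{\Psi_{m^{(a)}}}{z-x_a},\tag{VIII.1}$$

where $m^{(a)}$ has the $a$-th sign reversed. The residues sum to zero. So the raising operator annihilates $\Psi$, and $\Psi\in\mathbb V$.

Compare the constant terms of (VIII.1) at a point $x_a$ carrying $\bar\psi_+$. For components with $m_a=\epsilon_a=-1$, we find
$$\frac1q\partial_{x_a}\Psi_m=\sum_{b\ne a}\frac{e_b\Psi_m+1_{m_b\ne m_a}\Psi_{(ab)m}}{x_a-x_b}.$$
Here $e_b=\frac12(m_am_b-\epsilon_a\epsilon_b)$. So the numerator is the $m$-component of $(\Omega_{ab}-\frac12\epsilon_a\epsilon_b)\Psi$. Using $G^+$ gives the same equation when $m_a=\epsilon_a=+1$.

The difference between the two sides of (I.1) is thus an invariant tensor whose components with $m_a=\epsilon_a$ vanish. Such a tensor is zero. The conjugate equations follow in the same way. ∎

### VIII.2 Uniqueness and Normalization

Near $x_a=x_b$, solutions of (I.1) split into a singlet type, with exponent $-3q/2$, and a triplet type, with exponent $q/2$. Since $0<2q<1$, a single-valued solution has no mixed terms.

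For $\epsilon_a=-\epsilon_b$, the leading singlet coefficient solves the equations for the remaining points. This is because $\Omega_{ac}+\Omega_{bc}$ vanishes on the singlet. We obtain a *fusion* map $\mathcal E_N\to\mathcal E_{N-1}$. In terms of fields, it inserts $\lim|x_a-x_b|^{2q}\phi(x_a)\bar\phi(x_b)$.

**Lemma VIII.2.** *The fusion map is injective. Hence $\dim\mathcal E_N\le1$.*

**Proof.** Write $\hat\Psi=\sum f_i\otimes\bar g_i$, where the $g_i$ are a basis of local solutions. Suppose the fusion vanishes. Then every $f_i$ is of triplet type at each collision of opposite signs, on every branch.

Take a real base point with alternating signs. Each elementary braid then multiplies $f_i$ by $e^{i\pi q/2}$. It follows that $f_i\prod_{a<b}(x_a-x_b)^{-q/2}$ is single valued and equivariant under all permutations. It is regular at generic points of every collision divisor, so it is entire by Hartogs' theorem.

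But $\sum_{a<b}\Omega_{ab}=-3N/2$ on $\mathbb V$, so this entire function is homogeneous of negative degree. It must vanish. ∎

**Proof of Theorem I.1.** The infinite-volume limits were constructed in §IV. Fix a scaling limit. Let $\mu_N$ be the number obtained by fusing all $N$ pairs in its $2N$-point function, with $\mu_0=1$. By Proposition VIII.1 and Lemma VIII.2, $\mu_N$ determines that function and all its descendants.

Reflection positivity gives $\mu_N\ge0$ and $\mu_N^2\le\mu_{N-1}\mu_{N+1}$. To see this, use products of fused pairs, with or without one extra $\phi$ approaching the mirror.

Proposition VI.2 passes to the scaling limit, since the region where $F$ is within $s$ of a field $\phi$ contributes $O(s^{1-2q})$. Place $\mathcal S$, its reflection, and $N$ fused pairs at mutual distances of order $T$. Each fused pair is $\prec1$.

The observable $\mathcal S$ involves $k+2$ members of the multiplet of $\phi$. So the expectation equals $\gamma\,\mu_{N+k+2}$, where $\gamma$ is an integral of the normalized element of $\mathcal E_{k+2}$. (Put $\gamma=0$ if that space is zero.) It depends on $L$ and $T$, but not on $N$ or on any subsequence. The product rule gives

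$$|\gamma\,\mu_{N+k+2}-\mu_N|\le C_N\big(L^{-q}+C_LT^{-1/2}\big).$$

Let $T\to\infty$ and then $L\to\infty$. The case $N=0$ shows that $\mu_{k+2}>0$ and that $\gamma\to1/\mu_{k+2}$. Thus $\mu_{k+2}$ depends only on $k$. Write it as $\alpha_k^{k+2}$.

The general case gives $\mu_{N+k+2}=\alpha_k^{k+2}\mu_N$. The sequence $\mu_N/\alpha_k^N$ is log-convex and periodic, so it is identically one. In particular, $\phi\ne0$ and $\dim\mathcal E_N=1$.

Every subsequential scaling limit of the $2N$-point function therefore equals $\alpha_k^N\mathcal M_N$. Hence the full limit $t\to\infty$ exists. This proves part (a), and completes part (b). ∎

**Remark.** For $k=1$, the three-point function $\langle F(y)\phi(0)\phi(1)\rangle$ has modulus $\frac23\alpha_1^{3/2}|y|^{-4/3}|y-1|^{-4/3}$. By Proposition VI.2, its integral is $-1$. Evaluating the integral gives
$$\alpha_1=\Big(\frac3{2\pi}\Big)^{2/3}\frac{\Gamma(2/3)^2}{\Gamma(1/3)^2}.$$
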